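# Identities and communities in anonymous preferential attachment graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the local limit of the preferential attachment graph decides two global inference problems, and that neither has a computationally hard phase. The observer sees only unlabelled graphs, with no arrival times and no seeds. Given two subsampled copies of the graph, an algorithm with running time $n^{1+o(1)}$ matches a positive fraction of the vertices whenever any method can. The threshold is explicit, and the fraction of vertices that can be identified up to a short list is a percolation probability of the limit. Given one graph with any number of symmetric communities, an algorithm with the same running time attains the optimal accuracy, which is the reconstruction accuracy of the limit. With many communities it succeeds far below the Kesten–Stigum bound.

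## 1. Introduction

The preferential attachment graph of Barabási and Albert [4] is the standard model of a growing network. Berger, Borgs, Chayes and Saberi [6] proved that it converges locally to an explicit tree, the Pólya-point graph. One would like to know which global questions this limit also answers. It is known to determine the giant component under percolation [2, 15]. Here we consider two questions of inference, both of which are believed to have hard phases on the usual static random graphs.

The first is de-anonymization [23]: match the vertices of two noisy, unlabelled copies of one network. For sparse Erdős–Rényi graphs, partial recovery is possible when the common edges percolate [10, 12]. Efficient algorithms are known only when the squared correlation exceeds Otter's constant $0.338\ldots$ [13, 19], and there is evidence that this is a real barrier [11]. Korula and Lattanzi [17] treated preferential attachment graphs, given linearly many matched pairs as seeds. Seeded algorithms for other power-law graphs appear in [8, 26].

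The second is community detection. In the stochastic block model with many communities, recovery is possible below the Kesten–Stigum bound [1, 3], but is conjectured to be hard there [9]. Hajek and Sankagiri [14] studied preferential attachment with communities, in the model of Jordan [16]. They assumed that the arrival times are known, derived a message passing algorithm under an independence assumption, and proposed seeding it with the earliest vertices. Related growth models are studied in [5, 7, 25], and Wang and Wang [24] recover the communities of hubs from the degrees of their neighbours.

In this paper we find the exact thresholds of both problems and reach them in almost linear time, from unlabelled data alone. In both cases the answer is a quantity defined on the Pólya-point graph.

Our algorithms use the fact that the graph contains a copy of its own growth at every scale. They solve the problem exactly for the few vertices of largest degree, and then lower the degree threshold by a constant factor at a time, without making any error. For communities, the main step is an exact simulation on the limit tree. The types of the hubs can be converted into the types on an entire distant boundary, by rescaling time slightly in each generation.

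This mechanism resembles threshold saturation in spatially coupled codes [18], although here the coupling is not designed and the positions are hidden. Matching in order of decreasing degree, and using paths to matched vertices as witnesses, go back to [8, 17, 22, 26]. Our impossibility proofs follow ideas of [12] and [21], and Section 7 adapts an argument of Mossel [20].

## 2. Definition of the model and statements of results

### 2.1. Definition of the model

Fix integers $m\ge2$ and $q\ge1$ and a real $\delta>-m$, and set
$$a=m+\delta,\qquad \theta=\frac m{m+a},\qquad \chi=1-\theta .$$
For $-1/(q-1)\le\rho\le1$, let
$$P_\rho(b,b')=\rho\,\mathbf 1\{b=b'\}+\frac{1-\rho}q,\qquad b,b'\in[q].$$
These channels are affine in $\rho$, and $P_\rho P_{\rho'}=P_{\rho\rho'}$. We fix $\rho$ in the interior of its range.

Start from a fixed finite graph whose vertices have *types* in $[q]$. We assume that every type occurs and that $\deg+\delta>0$ at every vertex. Each later vertex $c$, named by its birth time, receives a uniform type $\sigma_c$ and fills $m$ *slots* in turn. Slot $(c,i)$ first draws a type $b_{c,i}$ from $P_\rho(\sigma_c,\cdot)$. It then draws a *target* $u<c$ of that type, with probability proportional to the current value of $\deg(u)+\delta$, and an edge is added. We call $c$ the *owner* of the slot and a *follower* of $u$.

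Let $G_n$ be the graph on the first $n$ vertices. The sequential model of [6] is the case $q=1$, $\delta=2m\alpha/(1-\alpha)$. An *anonymous copy* of a graph is the undirected multigraph with its vertices renamed by a uniformly random permutation.

### 2.2. The Pólya-point graph

The Pólya-point graph with horizon $T$ is a rooted tree. Each vertex has a birth time $x_u\in(0,T]$, a strength $\gamma_u$ and a *weight* $w(u)=\gamma_ux_u^{-\theta}$. It is generated by the following rules, with all choices conditionally independent.

- The root has a uniform birth time, a $\Gamma(a)$ strength and $m$ free slots.
- The new followers of $u$ are born at the points of a Poisson process on $(x_u,T]$ with intensity $w(u)\,d(y^\theta)$. Each has a $\Gamma(a)$ strength and uses a uniformly chosen slot for its edge to $u$. Its other $m-1$ slots are free.
- A free slot of a vertex born at $y$ has a target born at $x\in(0,y)$ with density $\chi x^{\chi-1}y^{-\chi}$. The target has a $\Gamma(a+1)$ strength and $m$ free slots.

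For $T=1$ this is the tree of [6], whose positions are $x_u^\chi$. Multiplying all birth times by a constant changes only the horizon.

Declare edges open independently with probability $\pi$. Let $\zeta(\pi)$ be the probability that the root starts an infinite open path, and $\zeta_2(\pi)$ the probability that it starts two disjoint ones. Hazra, van der Hofstad and Ray [15] proved that $\zeta(\pi)>0$ if and only if $\pi>\pi_c$. Here $\pi_c=0$ for $\delta\le0$, and
$$\pi_c=\frac{\delta}{2\big(ma+\sqrt{m(m-1)a(a+1)}\big)}\qquad\text{for }\delta>0 .$$

We also give the root a uniform type, and pass types along the edges through independent copies of $P_\rho$. Let $A_\ell$ be the best probability of guessing the type of the root from the tree and the types at distance $\ell$. The *reconstruction accuracy* is the decreasing limit $A=\lim A_\ell\ge1/q$.

### 2.3. Main results

Our algorithms know the parameters of the model. Running times count arithmetic operations and hold with high probability, that is, with probability tending to one.

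For the first problem let $q=1$ and $0<s<1$. Form $G^1$ and $G^2$ by retaining each edge of $G_n$ in each of them independently with probability $s$. The observer receives independent anonymous copies of $G^1$ and $G^2$. Two vertices are *partners* if they come from the same vertex of $G_n$.

**Theorem 2.1.**

(i) *An algorithm with running time $n^{1+o(1)}$ outputs a set of pairs of which, in expectation, at least $(\zeta_2(s^2)-o(1))n$ are partners and $o(n)$ are not.*

(ii) *For every $\varepsilon>0$ there are $M<\infty$ and an algorithm with the same running time that gives each vertex of $G^1$ a list of at most $M$ vertices of $G^2$, such that the expected fraction of lists containing the partner is at least $\zeta(s^2)-\varepsilon-o(1)$.*

(iii) *For every rule with lists of size $o(n)$, efficient or not, this fraction is at most $\zeta(s^2)+o(1)$.*

*In particular, a positive fraction of the vertices can be matched if and only if $s^2>\pi_c$, and then it can be done in almost linear time.*

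We always have $\pi_c<0.15$, well below Otter's constant. For the Barabási–Albert graph, every $s>0$ suffices.

For the second problem let $q\ge2$. The *agreement* of a labelling $\hat\sigma$ is the maximum, over permutations $\varpi$ of $[q]$, of the fraction of vertices with $\varpi(\hat\sigma_v)=\sigma_v$.

**Theorem 2.2.**

(i) *Given an anonymous copy of $G_n$, an algorithm with running time $n^{1+o(1)}$ achieves expected agreement at least $A-o(1)$.*

(ii) *Every estimator has expected agreement at most $A+o(1)$, even if it is given the birth times.*

The spectral radius of the mean offspring operator of the tree is $1/\pi_c$ [15], so the Kesten–Stigum condition reads $\rho^2>\pi_c$. The next result shows that for $\delta>0$ and large $q$, the algorithm goes far below it.

**Proposition 2.3.** *If $0\le\rho\le\pi_c$, then $A=1/q$. If $\pi_c<\rho<1$, then $A>1/q$ for all sufficiently large $q$.*

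## 3. Hubs in the Pólya-point graph

In this section $\Phi$ is large, and a *hub* is a vertex of weight at least $\Phi$. Constants do not depend on $\Phi$.

The *block* of $u$ with horizon $t$ consists of $u$ and all vertices reached from it by successive steps to new followers born before $t$. It is finite almost surely, since the expected number of such paths with $\ell$ steps is at most $w(u)t^\theta(a\theta\log(t/x_u))^{\ell-1}/(\ell-1)!$.

Starting from a free slot, which has *generation* $0$, we give generation $g+1$ to the free slots in the block of the target of a slot of generation $g$. Starting from the root, we begin with the free slots of its block.

A *slot at time $y$* is a free slot of a vertex born at $y$. We often use the following consequence of the definition.

**(R)** For $y'<y$, a slot at time $y$ has a target born before $y'$ with probability $(y'/y)^\chi$. On this event, the branch behind it has the law of the branch behind a slot at time $y'$.

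### 3.1. Percolation

Call a path *short* if it ends at a hub, has length at most $C\log\Phi$, and all its vertices after the first have weights in $[\Phi^{-C},\Phi^C]$.

**Lemma 3.1.** *Let $\pi_c<\pi<1$. There are $c,C>0$ such that the following hold.*

(a) *A slot at time $y\in[1/\Phi,1]$, with $T\ge y$, starts an open short path with probability at least $c$.*

(b) *Let $T=1$ and fix $R$. With probability tending to one as $\Phi\to\infty$, every vertex within distance $R$ of the root that starts two disjoint infinite open paths also starts two disjoint open short paths.*

(c) *Almost surely, an infinite open cluster contains a vertex that starts two disjoint infinite open paths. Moreover $\zeta_2(\pi)>0$.*

*Proof.* Let $z$ be the probability that a slot at time $y$ starts an infinite open path with birth times at most $y$. By scaling, $z$ does not depend on $y$. It is positive, because for $y=T=1$ the birth time and strength of the target have a law equivalent to that of the root.

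Let $Z_g$ count the slots of generation $g$ whose owners are joined to the start by open edges. Given the past, $Z_{g+1}=0$ with probability at least $(1-\pi)^{Z_g}$. Hence $Z_g\to\infty$ whenever the cluster is infinite. Each of these slots independently starts an infinite open path with probability at least $z$. This proves (c), the last claim following from $m\ge2$.

For (a), fix $M>4/z$ and explore the branch of a slot at time $y$ with horizon $y$. Choose $g$ with $\mathbb P(Z_g\ge M)\ge z/2$. Then choose $B$ such that, with probability at least $1-z/4$, the blocks up to the slots of generation $g$ have at most $B$ edges in total, birth times at least $y/B$, and strengths in $[1/B,B]$.

On this last event, call the slots of generation $g$ the *descendants* of the initial slot. Otherwise it has no descendants. Repeat the construction from each descendant, with its own time as horizon. The descendants reached by open edges form a Galton–Watson process with bounded offspring, and
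$$\mathbb P(\text{at least $M$ open descendants})\ge z/4. \tag{3.1}$$
The process is supercritical. After $O(\log\Phi)$ iterations it therefore has at least $\Phi^{1+\chi/\theta}$ members, with probability bounded below. All weights met so far lie in $[\Phi^{-C},\Phi^C]$.

Consider a member at time $y'$. With probability at least $c'\Phi^{-\chi/\theta}$, its edge is open and its target has birth time in $\Phi^{-1/\theta}[y'/2,y']$ and strength in $[1,2]$. Such a target is a hub. These trials are independent, which proves (a).

For (b), an infinite path from a vertex near the root eventually leaves the ball of radius $R+1$ through one of finitely many edges. If the open branch behind such an edge is infinite, then its counts $Z_g$ tend to infinity. Apply (a) to its slots in a large fixed generation, and then let $\Phi\to\infty$. The fixed initial part of the path is absorbed by increasing $C$. ∎

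### 3.2. Simulating a boundary from the hubs

Call a path *admissible* if no vertex before its last is a hub, all its birth times are at most $2$, and it makes at most $C\log\Phi$ steps from an owner to a target. In part (a) below, paths start at the target of the given slot.

**Lemma 3.2.** *Suppose $A>1/q$, and fix $\tau\in(0,1]$. There are $c,C>0$ such that the following hold for $t\in[1/2,1]$ and $T\ge(1+\tau)t$. An observer knows the tree with its birth times and strengths, and the types of the hubs at the ends of admissible paths.*

(a) *From the branch behind a slot at time $t$, the observer can produce a guess whose law, given the type of the target, is $P_{\rho_1}$ with $\rho_1\ge c$.*

(b) *Given that the root is born before $t$, the observer can guess its type with probability at least $A$.*

*Proof.* For a slot at time $y\le t'$, let $U_g(y,t')$ be the following observation, whose *input* is the type of the target. For $g=0$ it is the input itself. For $g\ge1$ it consists of the blocks with horizon $t'$ up to generation $g$, with their birth times but not their strengths, together with the types of the targets of generation $g$.

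Thus $U_{g+1}(y,t')$ is the first block together with an observation $U_g$ behind each of its free slots. Multiplying the birth times by $e^h$ turns $U_g(y,t')$ into $U_g(ye^h,t'e^h)$.

The revealed types lie on a finite cutset. By the Markov property, they are at least as informative as the types on a sufficiently distant sphere. The target of a slot at time $T$ has a law equivalent to that of the root. Since $A>1/q$, the optimal guess from $U_g(t',t')$, with ties broken uniformly, therefore has a channel $P_{c_g}$ with $c_g\ge c>0$. This bound is uniform in $g$ and $t'$.

We first allow the observer to see the types of all hubs. We will choose $\varepsilon,h\in(0,1/2]$ and $t_0$, put $t_g=t_0e^{hg}$, and prove the following statement by induction.

**(H$_g$)** From the branch behind a slot at time $y\le t_g$, the observer can run a procedure that fails with probability exactly $\varepsilon$, independently of the type of the target. Given success and that type, the output is a sample of $U_g(y,t_g)$ with that input.

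For $g=0$, take $t_0$ of order $\Phi^{-1/\theta}$, so small that the target is a hub with probability at least $1-\varepsilon$. The observer reports its type, and adds artificial failures to make the failure probability exactly $\varepsilon$.

Assume (H$_g$). Reveal the true first block with horizon $t_{g+1}$. For each of its free slots, with owner $v$ born at $y$, we must produce $U_g(y,t_{g+1})$ with an input drawn from $P_\rho(\sigma_v,\cdot)$. These samples must be conditionally independent given the block and its types.

*The true branch.* By (R), (H$_g$) and rescaling, the branch behind the slot gives exactly such a sample with probability
$$1-\varepsilon':=(1-\varepsilon)e^{-\chi h}.$$
Otherwise it gives nothing. We make up for this loss using followers of $v$ outside the block.

*Probes.* A *probe* of $v$ is a new follower born in $(t_{g+1},(1+\tau)t_{g+1}]$. It is *usable* if its first free slot has a target born before $t_g$, and (H$_g$) succeeds there. Each probe is usable with probability at least $1/8$. A usable probe yields a guess of $\sigma_v$ with channel $P_{\rho^2c_g}$, independently of the other probes.

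Choose $\xi>0$ so small that $\rho(1+\xi)/(1-\xi)$ is a valid channel parameter. Then choose $\ell$ so that the plurality of $\ell$ such guesses, with uniform tie-breaking, has a channel $P_{\rho_2}$ with $\rho_2\ge1-\xi$.

Given the shape and birth times of the block, the variables $\gamma_v(t_{g+1}/x_v)^\theta$ are independent. Each has a Gamma law with shape at least $a$ and rate $1$, by conjugacy with the Poisson process of followers. The number of probes of $v$ is Poisson, with mean $(1+\tau)^\theta-1$ times this variable. So each $v$ independently has at least $m\ell$ usable probes with probability at least some $\lambda_0>0$. The constant $\lambda_0$ does not depend on $g$, $\varepsilon$, $h$ or $\Phi$.

Mark each free slot of the block independently with probability $\lambda=\lambda_0/m$. The probability that $v$ has a marked slot is at most $\lambda_0$. Using extra randomness, we can therefore generate the marks so that this happens only when $v$ has at least $m\ell$ usable probes. Given the block, the marks are independent of each other, of all types, and of the branches behind its free slots. Give each marked slot its own $\ell$ usable probes.

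*The simulation.* Now choose $\varepsilon$ and $h$ so small that $\varepsilon'\le\xi\lambda$, and put
$$\rho'=\rho\Big(1+\frac{(1-\lambda)\varepsilon'}\lambda\Big).$$
Each slot is treated in one of three ways.

- If it is marked, pass the plurality of its probes through $P_{\rho'/\rho_2}$, and generate a fresh $U_g(y,t_{g+1})$ with the result as input.
- If it is unmarked and its true branch gives a sample, use that sample.
- Otherwise, generate a fresh sample with a uniform input.

The resulting input is drawn from the channel with parameter
$$\lambda\rho'+(1-\lambda)(1-\varepsilon')\rho=\rho .$$
Different slots use different branches and different probes, so the samples are conditionally independent. We have produced $U_{g+1}(y,t_{g+1})$ exactly and without failure. Adding artificial failures gives (H$_{g+1}$).

Choose $t_0$ so that $t_g=t$ for some $g\ge1$ with $g=O(\log\Phi)$. Omitting the artificial failure in the last step proves (a). Applying the last step to the block of the root proves (b).

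Finally, the procedure uses only birth times up to $(1+\tau)t\le2$, and at most $g+1$ steps to targets along any path. Behind the first hub on each path, the observer can regenerate the tree and its types from their conditional law. Hence only hubs at the ends of admissible paths are needed. ∎

**Lemma 3.3.** *With probability tending to one as $\Phi\to\infty$, all admissible paths have length $O(\log^2\Phi)$ and weights at least $\exp(-\log^3\Phi)$.*

*Proof.* A follower born at $y$ satisfies $\mathbb E[w;\,w<\Phi]\le\min(ay^{-\theta},\Phi)$. Put
$$\mu=\int_0^2\min(ay^{-\theta},\Phi)\,d(y^\theta)=O(\log\Phi).$$
From a non-hub, the expected number of admissible runs of $\ell\ge1$ steps to followers is at most $2\Phi\mu^{\ell-1}/(\ell-1)!$. The sum of $2^\ell$ over all runs thus has expectation $\Phi^{O(1)}$.

An admissible path consists of $O(\log\Phi)$ runs, separated by steps with at most $m$ choices each. Hence
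$$\mathbb E\sum_{\text{admissible paths}}2^{\text{length}}\le\exp(O(\log^2\Phi)),$$
and Markov's inequality bounds the lengths. Each new vertex has a fresh Gamma strength, so its weight is below $x$ with conditional probability $O(x^a)$. A union bound gives the claim about weights. ∎

## 4. The Pólya urn representation at all scales

### 4.1. The representation

Condition on all $\sigma_c$ and $b_{c,i}$. Let $W_v$ be the total of $\deg+\delta$ over the vertices of type $\sigma_v$ born before $v$, just after $v$ has filled its slots. Among later slots that choose one of these vertices or $v$ itself, the choices of $v$ form a Pólya urn started from $(a,W_v)$. The proof of [6, Theorem 2.1] therefore applies within each type and gives the following description.

Take independent $\gamma_v\sim\Gamma(a)$ and $\Gamma_v\sim\Gamma(W_v)$, and define recursively
$$\phi_v=S_{\sigma_v}(v)\frac{\gamma_v}{\Gamma_v},\qquad S_b(v)=\sum_{u<v,\ \sigma_u=b}\phi_u .$$
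The initial vertices have independent $\phi_u\sim\Gamma(\deg(u)+\delta)$, and for them we set $\gamma_u=1$. Let $\mathcal F$ be generated by all these variables and all $\sigma_c$, $b_{c,i}$. Given $\mathcal F$, the slots are independent. Slot $(c,i)$ chooses a vertex $u<c$ of type $b_{c,i}$ with probability $p(c,u)=\phi_u/S_{\sigma_u}(c)$.

We defer the proof of the next lemma to Section 4.4.

**Lemma 4.1.** *Almost surely there are constants $S_b^*>0$ and $C<\infty$ such that, for all $u$, $c$ and $b$,*
$$S_b(c)=S_b^*\,c^\chi e^{\pm Cc^{-1/3}},\qquad \phi_u=S^*_{\sigma_u}\frac{q\chi}a\gamma_uu^{-\theta}e^{\pm Cu^{-1/3}}, \tag{4.1}$$
$$C^{-1}u^{-2/a}\le\gamma_u\le C\log(2u). \tag{4.2}$$
*Moreover, up to time $c$, the numbers of vertices and of slots of type $b$ are $c/q\pm Cc^{2/3}$ and $mc/q\pm Cc^{2/3}$.*

Let $\mathcal G$ be the event that this holds with a given $C$. We work on $\mathcal G$, let constants depend on $C$, and let $C\to\infty$ after $n\to\infty$. On $\mathcal G$,
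$$p(c,u)=\frac{q\chi}a\gamma_uu^{-\theta}c^{-\chi}e^{\pm2Cu^{-1/3}} . \tag{4.3}$$
Summation by parts shows that the conditional mean in-degree of $u$ in $G_N$ is
$$\Lambda(u,N)=\gamma_u\big((N/u)^\theta-1\big)+O\big(\gamma_u(N/u)^\theta u^{-1/3}\big). \tag{4.4}$$
By (4.3), it is also at least a constant times $\gamma_u(N/u)^\theta$ when $N$ is large and $u\le\sqrt N$.

### 4.2. Scales

At *scale* $k$, define the weight and the observed weight of $u$ by
$$w(u)=\gamma_u(k/u)^\theta,\qquad \hat w(u)=\deg_{G_n}(u)\,(k/n)^\theta .$$
Define $\hat w^i$ in the same way, using $\deg_{G^i}(u)/s$.

Let $k_0=\lceil\log\log n\rceil$ and $k_j=2^jk_0$. Let $J$ be maximal with $k_J\le n\exp(-(\log\log n)^7)$. At an *intermediate scale* $k=k_j$, $0\le j\le J$, put
$$\Phi=\log^2k,\quad L=\lceil\log^3\Phi\rceil,\quad K=e^L,\quad N=\lceil kK^{2/\theta}\rceil,\quad \eta=e^{-20L^2},$$
and call $u$ *light* if $1/(4K)\le w(u)\le4K$. We add a subscript $j$ when the scale needs to be specified.

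At the *final scale* put
$$k=N=n,\quad D=\Phi_J(n/k_J)^\theta,\quad L=\lceil\log^3D\rceil,\quad K=e^L,$$
and call $u$ light if $w(u)\le4K$. At every scale, $K^L=k^{o(1)}$.

Let $\nu=\theta/(4\theta+8/a)$. By (4.2), vertices born before $k^{2\nu}$ have weight at least $k^{\theta/2}/C$. Light vertices are therefore born in $[k^{2\nu},N]$, and their conditional mean degree in $G_N$ is at most $K^4/2$. At intermediate scales, (4.2) also shows that vertices of weight at least $\Phi/8$ are born before $k$.

By Bernstein's inequality, with high probability every degree in $G_n$ is within $O(\sqrt{\Lambda\log n}+\log n)$ of $\Lambda=\Lambda(u,n)$. Combining this with (4.4), we obtain at all intermediate scales and for all $u$ that
$$|\hat w(u)-w(u)|\le\eta\big(w(u)+1/K\big)\quad\text{or}\quad \min(\hat w(u),w(u))>k^{\theta/3}. \tag{4.5}$$
At the final scale the same holds with the bound $(w(u)+D)/10$. Both statements also hold for $\hat w^1$ and $\hat w^2$. We assume them from now on.

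### 4.3. Comparison with the limit

The *exploration* from a light vertex is the breadth-first search in $G_N$ that reveals all edges at the light vertices reached at distance less than $3L$. It does not continue from other vertices. A *defect* is a newly revealed edge that leads to a vertex already found, or to a vertex born before $k^\nu$. Put $\beta=\nu\chi/2$ and $r=\lceil4/\beta\rceil+3$.

**Lemma 4.2.** *For fixed $j$, the exploration from a given light vertex has at least $j$ defects with conditional probability at most $k^{-\beta j+o(1)}$. With probability $1-O(k^{-2})$, all light vertices have degree at most $K^4$ in $G_N$, and all explorations have fewer than $r-2$ defects.*

*Proof.* An edge with a light endpoint has an owner born after $k^{2\nu}$. By (4.3), any specified such edge has probability at most $k^{-\beta}$. The probability that a given slot of a light vertex chooses a target born before $k^\nu$ is also at most $k^{-\beta}$.

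Take $j$ defects together with the search paths to their endpoints. They form a subgraph with $O(jL)$ edges, which has one of $k^{o(1)}$ shapes. Distinct edges use distinct, independent slots. Summing over the positions of the search edges costs a factor at most $K^4$ for each edge, and each defect contributes a factor at most $mk^{-\beta}$. This proves the first claim. The others follow from Chernoff's bound and a union bound over $N=k^{1+o(1)}$ roots. ∎

A *pattern* is a finite rooted tree with the following data. Each edge has a direction and a slot number and, in the matching problem, a record of the copies that retain it. Each vertex has a type, a weight and an integer birth time in $[k^\nu,N]$. Some light vertices are declared *complete*.

A pattern *occurs* in $G_N$ if it is a subgraph with these data and contains all followers in $G_N$ of its complete vertices. We define occurrence in the Pólya-point graph with horizon $N$ in the same way. There the roots must agree, weights are $\gamma_u(k/x_u)^\theta$, and birth times are rounded up.

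**Lemma 4.3.** *Let $f\ge0$ be a function of patterns with at most $K^{13L}$ vertices. Uniformly in $f$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{\text{occurrences in }G_N}f\Big]\le(1+o(1))\,N\,\mathbb E\Big[\sum_{\text{occurrences in the tree}}f\Big].$$

*Proof.* Write $\Gamma_a(d\gamma)$ for the $\Gamma(a)$ law, and note that $\Gamma_{a+1}(d\gamma)=(\gamma/a)\Gamma_a(d\gamma)$ and $\theta/m=\chi/a$. By the Mecke formula, $N$ times the intensity of a pattern in the tree is
$$\prod_u\frac{dx_u\,\Gamma_a(d\gamma_u)}q\ \prod_{c\to u}P_\rho(\sigma_c,\sigma_u)\frac{q\chi}a\gamma_ux_u^{-\theta}x_c^{-\chi}\ \prod_{u\text{ complete}}e^{-\gamma_u((N/x_u)^\theta-1)} . \tag{4.6}$$
The second product is over edges, from owner to target. Retention marks contribute the same factor in both models.

In $G_N$, condition on $\mathcal F$. The specified edges are present with probability $\prod\mathbf 1\{b_{c,i}=\sigma_u\}p(c,u)$. Independently, the slots of vertices outside the pattern avoid the complete vertices with probability at most $\exp(-\sum_{u\text{ complete}}\Lambda(u,N)+o(1))$. Substitute (4.3) and (4.4). There are $k^{o(1)}$ factors, each with relative error at most $k^{-\nu/3+o(1)}$.

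Now average over the independent variables $(\sigma_c,b_{c,\cdot},\gamma_c)$ of the vertices in the pattern. This gives $(1+o(1))$ times (4.6) at integer birth times. Finally, move each birth time $u$ within $(u-1,u]$, keeping the weight fixed. Since $\gamma_u=O(\log k)$ on $\mathcal G$, this changes (4.6) by a factor $1+o(1)$, and it turns the sum into the integral. ∎

In the exploration from $v$, the *branch* of a follower of $v$ consists of the vertices first reached through it. The branch is *clean* if no defect has an endpoint in it.

**Corollary 4.4.**

(a) *At the final scale, the exploration from a uniform vertex is within $o(1)$ in total variation of the corresponding exploration of the Pólya-point graph.*

(b) *At each intermediate scale, let $\mathcal E$ be a property of a root together with a collection of its follower branches. Suppose that in the tree, given any root born before $k$ with weight in $[\Phi/4,2\Phi]$, the following has probability at least $1-\exp(-c\log^{3/2}k)$: every collection obtained by deleting at most $2r$ follower branches has $\mathcal E$.*

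*Then with high probability, at all intermediate scales, the clean follower branches of every vertex with weight in $[\Phi/4,2\Phi]$ have $\mathcal E$.*

*Proof.* For (a), a uniform vertex is light and has an exploration without defects, with probability $1-o(1)$. By Lemma 4.3, the law of such explorations is at most $1+o(1)$ times the law in the tree.

For (b), Lemma 4.2 leaves at most $2r$ unclean branches. A failure thus gives a pattern consisting of a complete root, its clean follower branches, and at most $2r$ other followers as leaves. The tree contains at most $k^{o(1)}$ such patterns with root degree at most $K^4$. Its root has weight at least $\Phi/4$ and birth time after $k$ with probability at most $e^{-c'\Phi}$.

By Lemma 4.3, the expected number of failures is at most $k^{1+o(1)}\exp(-c''\log^{3/2}k)$. These bounds, and those of Lemma 4.2, sum to $o(1)$ over the scales $k_j$. ∎

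### 4.4. Proof of Lemma 4.1

The counts are sums of independent bounded variables, and (4.2) follows from the Borel–Cantelli lemma. Gamma tail bounds then give
$$\Gamma_v=W_v+O(v^{2/3})=(m+a)v/q+O(v^{2/3}).$$
Hence $\gamma_v/\Gamma_v=(q\chi/a)(\gamma_v/v)(1+O(v^{-1/3}))$. Furthermore,
$$\log\frac{S_b(c)}{S_b(u)}=\sum_{u\le v<c,\ \sigma_v=b}\log\Big(1+\frac{\gamma_v}{\Gamma_v}\Big)=\chi\log\frac cu+O(u^{-1/3}).$$
The last step is summation by parts, using $\sum_{v\le t}\mathbf 1\{\sigma_v=b\}\gamma_v=at/q+O(t^{2/3})$. This gives the first half of (4.1), and the second half follows from the definition of $\phi_u$. ∎

## 5. Proof of Theorem 2.1

Call an edge *open* if it is retained in both copies, so that $\pi=s^2$. In the analysis we identify partners.

### 5.1. Matching the hubs

**Start.** At scale $k_0$, match each vertex of $G^1$ with $\hat w^1\ge\Phi/2$ to the vertex of $G^2$ with the same degree rank.

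These pairs are correct with high probability. Vertices born after $k_0$ have observed weights below $\Phi/4$. For $v\le k_0$, concentration gives
$$\deg_{G^i}(v)=s\,\phi_v\sum_{c\le n}\frac m{S_1(c)}\,\big(1+O(n^{-\theta/3})\big),$$
where the sum is over non-initial vertices. For $u<v$, the ratio $\phi_v/\phi_u$ is a Gamma variable of fixed shape times an independent factor. So $|\log(\phi_v/\phi_u)|\le1/\log n$ has probability $O(1/\log n)$, and a union bound over $k_0^2$ pairs shows that the ranks agree.

**Round $j$, for $0\le j<J$.** At scale $k_j$, let $V^i=\{1/(2K)\le\hat w^i\le2K\}$. A *fan* at $u$ consists of $r$ paths in $G^i[V^i]$ from $u$ to already matched vertices. The paths have lengths between $1$ and $L$, and are disjoint except at $u$. Match two unmatched vertices if they have fans with corresponding endpoints.

*No wrong pair is created.* Suppose that $u\ne v$ have such fans and that all earlier pairs are correct. If a path of the fan at $u$ contains $v$, discard it and the corresponding path at $v$. The remaining paths at $u$ form a tree that avoids $v$. Follow each remaining path at $v$ until it first meets this tree.

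We obtain a subgraph of $G_n$ with at least $r-2$ independent cycles. By (4.5) its vertices are light, and they lie within distance $2L$ of $u$ in the subgraph. This contradicts Lemma 4.2.

*All hubs are matched.* Suppose $s^2>\pi_c$. We show by induction that every vertex with $w_j\ge\Phi_j$ is matched before round $j$. This holds for $j=0$.

A vertex with $w_{j+1}\ge\Phi_{j+1}$ and $w_j<\Phi_j$ has weight in $[\Phi/2,\Phi)$ at scale $k=k_j$. In the tree, such a root born before $k$ has a Poisson number of followers born in $(k,2k]$, with mean of order $\Phi$. By (R) and Lemma 3.1(a), each of their branches has probability bounded below of containing an open short path from the root. So at least $3r$ branches contain one, except with probability $e^{-c\Phi}$.

By Corollary 4.4(b), in $G_n$ every such vertex has $r$ clean branches containing open short paths. These paths lie in both $V^1$ and $V^2$, and their endpoints are matched. They form a fan in both copies, which completes the induction.

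After the last round, every vertex of weight at least $D$ at the final scale is matched.

### 5.2. Matching typical vertices

At the final scale let $V^i=\{\deg_{G^i}\le\sqrt K\}$, which consists of light vertices. A *signature* of $u$ is a tuple $(h,h',\ell,\ell')$ such that $G^i[V^i]$ contains paths of lengths $\ell,\ell'\in[1,L]$ from $u$ to matched vertices $h,h'$, disjoint except at $u$. Output the earlier pairs. Also output $(u,v)$ if $u$ is unmatched and $v$ is the only vertex of $G^2$ that shares a signature with it.

If $v\ne u$ shares a signature with $u$, then there are two different paths from $h$ to $h'$. The exploration from $u$ then has a defect. By Lemma 4.2, this happens for $o(n)$ vertices $u$ in expectation.

Every other vertex with two disjoint open short paths, for the hub threshold $D$, is matched correctly. Lemma 3.1(b) and Corollary 4.4(a) now give the counts in (i).

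In each round there are at most $n^{o(1)}$ fans or signatures at each vertex, and they can be compared by sorting. There are $O(\log n)$ rounds, so the running time is $n^{1+o(1)}$.

For (ii), we may assume $s^2>\pi_c$. By Lemma 3.1(c), we can choose $R$ so that with probability at least $\zeta(s^2)-\varepsilon/2$, the root has an open path of length at most $R$ to a vertex that starts two disjoint infinite open paths. Choose $M$ so that the ball of radius $2R$ has at most $M$ vertices with probability at least $1-\varepsilon/2$.

For each output pair $(u',v')$ with $u'$ within distance $R$ of $u$ in $G^1$, put the ball of radius $R$ about $v'$ in $G^2$ on the list of $u$. Return an empty list if a ball or the list exceeds size $M$.

Among the vertices whose $2R$-ball in $G_n$ has size at most $M$, only $o(n)$ lie within distance $R$ of a vertex whose exploration has a defect. For the others, Lemma 3.1(b) and Corollary 4.4(a) give the claimed success probability.

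### 5.3. The upper bound

Fix $R$ and $\kappa>0$, and divide birth times into bins of length $\kappa n$. Call a component of the open subgraph *tame* if it satisfies the following conditions.

- It has at most $R$ vertices, all born after $\kappa n$ and of degree at most $R$ in $G_n$.
- Every edge of $G_n$ that touches it joins birth times more than $2\kappa n$ apart.

By Corollary 4.4(a), the expected fraction of vertices in tame components tends to $1-\zeta(s^2)$ as $n\to\infty$, then $\kappa\to0$, then $R\to\infty$.

Call two tame components *equivalent* if the order-preserving bijection between them preserves:

- the open edges with their slot numbers;
- the retention marks of all slots;
- the bin of each vertex;
- the number of edges received by each vertex that are retained only in $G^2$.

The number of classes is bounded. For small $c>0$, all but an arbitrarily small fraction of the vertices in tame components therefore belong to a component with at least $cn$ other equivalent components.

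Given two equivalent components, let $f$ exchange them by this bijection and fix all other vertices. Apply $f$ to both ends of every edge retained only in $G^2$, and compose the anonymous naming of $G^2$ with $f$. Every edge still points to an earlier vertex, and all in-degrees are unchanged.

For $q=1$, the probability of a graph with its slots depends only on its in-degrees. The operation thus preserves probability. It is an involution, it leaves both observed graphs unchanged, and it exchanges the partners of $u$ and $f(u)$.

Let the lists have size at most $M_n=o(n)$. Let $X$ count the vertices whose list contains their partner and whose component is tame with at least $cn$ other equivalent components. Applying the involution to each pair $(u,f(u))$ gives
$$cn\,\mathbb EX\le\mathbb E\,\#\{(u,u'):\text{the partner of $u'$ is on the list of }u\}\le nM_n .$$
Hence $\mathbb EX=o(n)$, which proves (iii). ∎

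## 6. Proof of Theorem 2.2

Every labelling has agreement at least $1/q$, so in part (i) we may assume $A>1/q$. In particular $\rho\ne0$.

### 6.1. Labelling the hubs

Let
$$H_j=\{\hat w_j\ge\Phi_j\},\qquad V_j=\{1/K_j\le\hat w_j<\Phi_j\}.$$
The sets $H_j$ increase, and $H_0\subseteq[k_0]$. Put $Y=H_J\setminus H_{J-1}$, and let $F$ be the set of edges between $Y$ and $H_0$. We reserve $F$ for Section 6.2. The rounds below ignore these edges, although degrees are still computed in $G_n$.

**Round $j$, for $0\le j<J$.** Suppose that $H_j$ has been labelled. For each $v\in H_{j+1}\setminus H_j$, form the tree of self-avoiding paths from $v$ of length at most $L$ whose vertices, except possibly the last, lie in $V_j$. Give each path that ends in $H_j$ the label of its endpoint. Label $v$ by the most likely root type for the channel $P_\rho$ on this tree, computed by belief propagation.

**Lemma 6.1.** *With high probability, correct labels on $H_0$ lead to correct labels on all of $H_J$.*

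*Proof.* Work at scale $k=k_j$. By (4.5), each $v$ considered has weight in $[\Phi/4,2\Phi]$. The log-likelihood $\ell_b$ of root type $b$ is a sum over the edges at $v$. Each edge changes a difference $\ell_b-\ell_{b'}$ by a bounded amount, because $P_\rho$ has positive entries.

Define the *ideal* computation by using $w$ in place of $\hat w$, the true types of the hubs, and only follower branches. Call a vertex *ambiguous* if its weight is within a factor $e^{3\eta}$ of $\Phi$ or of $1/K$. Let $\mathcal E$ be the property that fewer than $\Phi^{3/4}$ branches contain an ambiguous vertex, and that the ideal computation has $\ell_{\sigma_v}-\ell_b\ge\Phi^{7/8}$ for all $b\ne\sigma_v$. We check the hypothesis of Corollary 4.4(b).

In the tree, the expected number of explored vertices is at most $K^{13L}$. Each new vertex is ambiguous with conditional probability $O(\eta)$. The number of follower branches containing an ambiguous vertex is therefore Poisson with mean at most one. It reaches $\Phi^{3/4}$ with probability at most $e^{-\Phi^{3/4}}$.

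Next consider the followers born in $(k,2k]$ whose first free slot has a target born before $k$. Their number is Poisson with mean of order $\Phi$. After rescaling time by $k$, apply (R) and Lemma 3.2(a) with $t=\tau=1$. Each such follower yields a guess of $\sigma_v$ with channel $P_{\rho^2\rho_1}$.

By Lemma 3.3, this guess uses only types available to the ideal computation, except with probability $o(1)$. In the exceptional case we discard it. Given root type $b$, the numbers of guesses equal to the various $b'$ are independent Poisson variables with means
$$\mu_{b,b'}=\mu\big(P_{\rho^2\rho_1}(b,b')+o(1)\big),\qquad\mu\ge c\Phi .$$

The tree with its weights and birth times is independent of the types. Since the Bhattacharyya coefficient can only increase when data are processed, for $b\ne\sigma_v$ we have
$$\mathbb E\,e^{(\ell_b-\ell_{\sigma_v})/2}\le\exp\Big(-\frac12\sum_{b'}\big(\sqrt{\mu_{b,b'}}-\sqrt{\mu_{\sigma_v,b'}}\big)^2\Big)\le e^{-c'\Phi}.$$
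Thus all ideal differences exceed $2\Phi^{7/8}$, except with probability $e^{-c''\Phi}$. Deleting $2r$ branches changes them by $O(1)$. Corollary 4.4(b) now shows that $\mathcal E$ holds for the clean follower branches of every $v$ under consideration.

Suppose inductively that the labels on $H_j$ are correct. On a clean branch without ambiguous vertices, (4.5) shows that the actual and ideal computations agree. The removal of $F$ does not affect such a branch. Indeed, an edge of $F$ can matter only if its endpoint in $Y$ lies in $V_j$. In that case $N\ge k_J^{2\nu}$, so $k^\nu>k_0$, and the edge is a defect.

The remaining $O(\Phi^{3/4})$ edges at $v$ cannot overturn a difference of $\Phi^{7/8}$. So $v$ is labelled correctly. ∎

### 6.2. Finding the initial labels

Run the rounds for each of the at most $q^{k_0}$ labellings of $H_0$. For $v\in H_0$, record in each run the empirical distribution of the labels at the other ends of its edges in $F$. Put two vertices of $H_0$ in the same group if all their recorded frequencies differ by at most $|\rho|/2$. We claim that, with high probability, the groups are the true types.

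First we count the edges of $F$. At scale $k=k_J$, put $\Phi'=2^\theta\Phi_{J-1}$. By (4.5), $Y$ lies between the two sets $Y^\pm$ of vertices with weights in $[\Phi e^{\mp3\eta},\Phi'e^{\pm3\eta}]$. Given $\mathcal F$, the number of edges to $v\in H_0$ from vertices of type $b$ in $Y^\pm$ is a sum of independent indicators. By (4.1), its mean is
$$(1+o(1))\frac{\phi_v}{S^*_{\sigma_v}}\sum_{k^{2\nu}\le c\le k}c^{-\chi}\,\mathbf 1\{c\in Y^\pm,\ \sigma_c=b\}\,\#\{i:b_{c,i}=\sigma_v\}.$$
For a fixed value of $\sigma_v$, the terms of this sum are bounded and independent. For either sign, their total expectation is
$$(1+o(1))\frac mqP_\rho(b,\sigma_v)\frac{ak^\theta}\theta\Big(\frac1\Phi-\frac1{\Phi'}\Big).$$
Apply Chernoff's bound to both sums, and use (4.1) and (4.2) to bound $\phi_v$ from below. Every $v\in H_0$ then has $n^{\theta-o(1)}$ edges in $F$, and the types at their other ends have distribution $P_\rho(\sigma_v,\cdot)+o(1)$. The correct run therefore separates vertices of different types.

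Now condition on the vertex and slot types, all degrees, the graph without $F$, the set of slots in $F$, and the anonymous names. This determines all runs. Exchanging the targets of two slots of $F$ with the same slot type preserves probability, because it preserves in-degrees and all of $Y$ is born after $H_0$.

The slots of $F$ of each type are thus distributed uniformly among the vertices of $H_0$ of that type, subject to their counts. Apply Hoeffding's inequality for sampling without replacement, with a union bound over the runs. Vertices of the same type have the same frequencies in every run, up to $o(1)$. This proves the claim.

Give distinct labels to the groups and keep the corresponding run. By Lemma 6.1 and symmetry, it labels $H_J$ correctly up to one permutation of $[q]$.

### 6.3. Labelling typical vertices

At the final scale, $H_J=\{\deg\ge D\}$. For each $v\notin H_J$, use the rule of Section 6.1 in the full graph, with labels on $H_J$ and paths of length at most $L$ through its complement.

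Every vertex of weight at least $2D$ lies in $H_J$. By Corollary 4.4(a), the success probability at a uniform vertex is within $o(1)$ of that of the following estimator on the tree. Call a vertex *known* if it has degree at least $D$ or weight at least $2D$. The estimator makes the optimal guess from the types of the first known vertices within distance $L$.

Apply Lemma 3.2(b) with hub threshold $2D$ and $t=1/(1+\tau)$. By Lemma 3.3, with probability $1-o(1)$, the hubs it uses lie within distance $L$. Each of them is a first known vertex or lies behind one. By the Markov property, their types can be simulated from those available to our estimator.

The success probability is therefore at least $A/(1+\tau)-o(1)$. Since $\tau$ is arbitrary and the algorithm does not depend on it, the expected agreement is at least $A-o(1)$.

There are $n^{o(1)}$ runs and rounds, and every tree of paths has size $n^{o(1)}$. This proves (i).

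### 6.4. The upper bound

Fix $\ell$, let $o$ be a uniform vertex, and let $B$ be the set of vertices at distance less than $\ell$ from $o$. By Corollary 4.4(a), with probability arbitrarily close to one, the ball of radius $\ell$ is a tree of bounded size whose birth times are of order $n$. Reveal $G_n$ with its slots and birth times, and all types outside $B$.

The posterior weight of an assignment of types is
$$\prod_{\text{slots }(c,i)\to u}\frac{P_\rho(\sigma_c,\sigma_u)}{W_{\sigma_u}(c,i)},$$
where $W_b(c,i)$ is the total of $\deg+\delta$ over the available vertices of type $b$. By Lemma 4.1, $W_b(c,i)\sim(m+a)c/q$ for the true types.

Changing the types in $B$ changes $W_b$ by a bounded function $\Delta_b$ of time. These functions have boundedly many jumps, vanish before a time of order $n$, and satisfy $\sum_b\Delta_b=0$. Each of the boundedly many slots with target in $B$ changes its denominator by a factor $1+o(1)$. The other slots change the logarithm of the product of denominators by
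$$\theta\int\sum_b\Delta_b(t)\,\frac{dt}t+o(1)=o(1).$$
The posterior on $B$ is thus asymptotically that of the broadcast process on the tree. No rule using the revealed data can guess $\sigma_o$ with probability greater than $A_\ell+o(1)$.

Given an estimator, choose a permutation $\varpi$ with probability proportional to $\exp(\sqrt n\,\alpha_\varpi)$, where $\alpha_\varpi$ is the fraction of vertices with $\varpi(\hat\sigma_v)=\sigma_v$. The expectation of $\alpha_\varpi$ is within $O(n^{-1/2})$ of the expected agreement. Omitting $B$ from these fractions changes the law of $\varpi$ by $o(1)$. After this omission, $\varpi(\hat\sigma_o)$ is a rule using only the revealed data. The expected agreement is therefore at most $A_\ell+o(1)$, and letting $\ell\to\infty$ proves (ii). ∎

## 7. Application to many communities

*Proof of Proposition 2.3.* For $\rho\ge0$, realize $P_\rho$ as follows. Each edge is open with probability $\rho$ and copies the type. A closed edge draws a fresh uniform type. If $\rho\le\pi_c$, the open cluster of the root is finite, so $A=1/q$.

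Let $\rho>\pi_c$, and use the descendants constructed in Lemma 3.1 with $\pi=\rho$. Take $M$ so large that $\mathbb P(\mathrm{Bin}(M,z/8)\ge2)\ge1/2$. The constants $z$ and $B$ do not depend on $q$.

Say that a slot *certifies* $b$ at level $0$ if its owner has type $b$. It certifies $b$ at level $j+1$ if at least two of its descendants certify $b$ at level $j$. By (3.1) and induction, a slot certifies the type of its owner at any given level with probability at least $z/8$.

Let $f_j$ be the supremum, over trees, of the probability of certifying a given type $b$ at level $j$ when the owner has a different type. Then $f_0=0$. Except with probability $B/q$, none of the at most $B$ edges leading to the descendants draws the fresh type $b$. The branches of the descendants are conditionally independent, so
$$f_{j+1}\le B/q+B^2f_j^2 .$$
For $q\ge4B^3$, this gives $f_j\le2B/q$ for all $j$.

Certification at level $j$ by the first slot of the root depends only on the tree and on types at distance at least $j$. Its probability is at least $z/8$ if the root has type $b$, and at most $2B/q$ otherwise. For large $q$ these bounds are separated uniformly in $j$, and hence $A>1/q$. ∎
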